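\documentclass{amsart}
\usepackage{fullpage,amssymb,mathrsfs}

\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathscr U}
\newcommand{\Hb}{\overline{\mathcal H}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\soc}{soc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{Irreducibility of compactified Hurwitz spaces}
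\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hurwitz spaces, weighted admissible covers, smoothable curve singularities}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, every reduced curve singularity of multiplicity at most nine is smoothable. An example of Stevens shows that the bound is sharp. We deduce the complete list of degrees, genera and weights for which the Hurwitz space is dense in Deopurkar's space of weighted admissible covers, and, for covers with branch points, the list for which the latter space is irreducible.
\end{abstract}

\maketitle

\section{Introduction}

New birational models of a moduli space are usually obtained by admitting objects with worse singularities. Some of these objects may not be limits of smooth ones. The new space then has extra components and is no longer birational to the old one. It is therefore important to know exactly when this first happens.

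We settle this problem for Hurwitz spaces. Fix $d\ge 2$ and non-negative integers $g,h,b$ with
\[ 2g-2=d(2h-2)+b,\]
and let $\mathcal H^d_{g/h}$ be the stack of simply branched degree $d$ covers of smooth genus $h$ curves by smooth genus $g$ curves. Deopurkar \cite{Deo} embeds it in a stack $\mathscr H^d_{g/h}$ in which the branch points collide freely and the source may have arbitrary reduced singularities. For a rational weight $0<\epsilon\le 1$, this stack contains a proper open substack $\Hb^d_{g/h}(\epsilon)$ of \emph{$\epsilon$-admissible covers}, in which at most $1/\epsilon$ branch points coincide. He proves that $\mathcal H^d_{g/h}$ is dense for $d\le 3$, observes that it need not be for large $d$, and asks for which $d,g,h,\epsilon$ these stacks are irreducible \cite[\S 6]{Deo}.

The heart of the question is local: what is the least multiplicity of a curve singularity that cannot be smoothed? Non-smoothable singularities were found by Mumford \cite{Mum}, Pinkham \cite{Pin} and Greuel \cite{Gre}; see \cite{Ste25,Boz} for recent accounts. Stevens \cite[Proposition~10]{Ste89} showed that ten general lines through the origin of $\A^6$ are not smoothable. In the other direction, Chang \cite{Cha} proved that reduced covers of degree at most four are smoothable. He expected his method to reach degree five, and noted that the degrees from six to nine were open. Our main result closes the gap.

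\begin{thmintro}[Theorem~\ref{thm:main}]\label{thm:A}
Every reduced curve singularity of multiplicity at most $9$ over an algebraically closed field of characteristic zero is smoothable.
\end{thmintro}

There is no restriction on the $\delta$ invariant, the embedding dimension or the number of branches. The theorem and its proof yield the answer to Deopurkar's question.

\begin{thmintro}[Theorem~\ref{thm:hurwitz}]\label{thm:B}
Suppose $\epsilon b+2h-2>0$ and set $c=\min(b,\lfloor 1/\epsilon\rfloor)$. Then $\mathcal H^d_{g/h}$ fails to be dense in $\Hb^d_{g/h}(\epsilon)$ if and only if
\[ (d\ge 10,\ g\ge 4,\ c\ge 26)\qquad\text{or}\qquad (d\ge 15,\ g=3,\ c\ge 34).\]
For $b>0$, the stack $\Hb^d_{g/h}(\epsilon)$ is irreducible if and only if neither condition holds and, in addition, $h=0$ or $d$ is prime. The same is true of $\mathscr H^d_{g/h}$, with $c=b$.
\end{thmintro}

In particular, all the spaces of weighted admissible degree $d$ covers of genus zero curves are birational models of the Hurwitz space precisely when $d\le 9$. The genus three threshold agrees with Stevens's classification of singularities of low genus \cite{Ste96}.

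Let us explain the method. The arguments in low degree rest on structure theorems for finite covers, and none is available in our range. We study instead a minimal counterexample to Theorem~\ref{thm:A}. Its branch points stay together under every deformation. Two explicit deformations show that its multiplicity is $8$ or $9$, and that its blowup $A'$ satisfies $\m^3A'\subset A$. The first is an analogue of the Scott deformation of a plane curve \cite{dJvS98}. The second perturbs a plane projection by the square of an adjoint, an idea from the work of de Jong and van Straten \cite{dJvS90}.

The remaining singularities have unbounded $\delta$ invariant, and we make no attempt to classify them. We compare two estimates for the dimension of the component of the moduli stack on which the counterexample lies. An upper bound comes from counting subrings of $A'$, which is a problem about isotropic subspaces. A lower bound comes from minimality: an overring of colength one is smoothable, and the locus where the subring deforms along with it is cut out by few equations. The two bounds are incompatible unless the tangent directions are special along a line. In that case we attach the line to the blowup, smooth the resulting curve, and contract back. When the induction does not apply to this auxiliary curve, the blowup is singular enough for the count to succeed after all.

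Section~\ref{sec:prelim} sets up the moduli of orders and the blowup filtration. Section~\ref{sec:def} contains the three deformations, and Section~\ref{sec:count} the upper bounds. We prove Theorem~\ref{thm:A} in Section~\ref{sec:proof} and Theorem~\ref{thm:B} in Section~\ref{sec:hurwitz}.

\subsection*{Conventions}
Both theorems are statements about the geometric components of stacks locally of finite type over $\mathbf Q$. We may therefore work over $\C$, and we use analytic germs. An object \emph{deforms to} objects of some kind if it has arbitrarily small deformations of that kind. A finite algebra is \emph{curvilinear} or \emph{planar} if its local factors have embedding dimension at most one or at most two, respectively. For subspaces $F,G$ of an algebra, $FG$ is the span of the products. All the numerical invariants that we use are constructible in families, and we shrink irreducible families without comment to make them constant.

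\section{Preliminaries}\label{sec:prelim}

\subsection{Orders and their moduli}
Set $R=\C\{t\}$. An \emph{order} is a reduced $R$-algebra $A$ that is free of finite rank $d$. Its \emph{fiber} is $A/tA$. If $A$ has $r$ branches, its discriminant vanishes to order $b=2\delta(A)+d-r$. For a local order, we write $\m$ for the maximal ideal and $\n=\m/tA$. A local order is \emph{transversal} if its rank equals its multiplicity. Every reduced curve singularity becomes a transversal order when $t$ is taken to be a general element of $\m$.

Let $\U=\U_{d,b}$ be the stack of finite flat degree $d$ covers of the $t$-line with branch divisor of degree $b$. Precisely, it is the base change of the branch morphism of \cite[\S 3]{Deo} to the affine space of marked curves $(\P^1;\Sigma;\infty)$ with $\deg \Sigma=b$. By the main theorem of \cite{Deo}, it is a Deligne--Mumford stack of finite type. We use the following standard facts (compare \cite[\S 5]{Deo}).
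\begin{enumerate}
\item The deformation space of a cover is the product of the deformation spaces of its germs at the ramification points.
\item The covers with smooth source form an open substack of pure dimension $b$.
\item A cover lies in the closure of this substack if and only if its singularities are smoothable, since $t$ lifts to any deformation of a germ.
\end{enumerate}
In particular, a singularity that deforms to smoothable singularities is smoothable.

Orders correspond to the covers branched only over $t=0$.

\begin{definition}
A \emph{family of orders} is an irreducible locally closed subset $\F\subset\U_{d,b}$ consisting of such covers. Its \emph{defect} is
\[ a(\F)=b-\dim\F.\]
\end{definition}

\subsection{The blowup filtration}
Let $A$ be a transversal order of rank $d\ge2$. Its blowup is the order $A'=\bigcup_N t^{-N}\m^N$. Set $B=A'/tA'$, and let $F_j\subset B$ be the image of $A'\cap t^{-j}A$. Then $F_0=\C$, we have $F_iF_j\subset F_{i+j}$, and $F_1$ generates $B$. Set
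\[ h_j=\dim F_j/F_{j-1},\qquad \rho=\dim A'/A=\sum_j jh_j.\]
The \emph{height} of $A$ is the least $s$ with $F_s=B$. Equivalently, it is the least $s$ with $\m^sA'=t^sA'\subset A$, so it does not depend on $t$. Since $F_1$ generates $B$, we have $h_j>0$ for $1\le j\le s$.

Let $W_j$ be the image of $A\cap t^jA'$ in the fiber of $A$. This is a decreasing multiplicative filtration with $W_1=\n$ and $W_{s+1}=0$. Its associated graded ring is $\bigoplus_j F_j/F_{j-1}$.

\begin{lemma}\label{lem:height}
We have $\n^{s+1}=0$. After an arbitrarily small change of $t$ within $\m$, we have $\n^s\neq0$.
\end{lemma}
\begin{proof}
The first statement follows from $W_{s+1}=0$. If the second fails, then for every $x\in\m$ and all small $\tau\in\C$, the ring $A$ contains
\[ \frac{t^s}{t-\tau x}=\sum_{N\ge0}\tau^Nt^{s-1}(x/t)^N.\]
Comparing coefficients in the finite dimensional space $A'/A$ gives $t^{s-1}(x/t)^N\in A$ for all $N$. The $N$th powers span $\m^N$, so $t^{s-1}A'\subset A$. This contradicts the definition of $s$.
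\end{proof}

\subsection{Collinear orders}
The \emph{rank} of a functional $\lambda\in B^\vee$ is the rank of the bilinear form $\lambda(xy)$ on $B$. The kernel of this form is an ideal.

Suppose $s\ge3$, so that $F_1^2\ne B$. A functional $\lambda\in(F_1^2)^\perp$ defines a cubic form $c_\lambda(x)=\lambda(x^3)$ on $F_1/\C$ and a pairing
\begin{equation}\label{eq:pairing}
 F_1/\C\times F_1^2/F_1\longrightarrow\C.
\end{equation}
The rank of the pairing is the number of variables needed to write $c_\lambda$.

\begin{definition}
A transversal order of height at least $3$ is \emph{collinear} if every $c_\lambda$ is the cube of a linear form.
\end{definition}

By \eqref{eq:pairing}, the condition on the $c_\lambda$ is automatic if $\dim F_1^2/F_1=1$. The next lemma explains the name.

\begin{lemma}\label{lem:line}
If $A$ is collinear, there are an ideal $J\subset F_1^2$ of $B$ and an element $x\in F_1$ such that $x$ generates $B/J$ and the image of $F_1$ in $B/J$ is $\langle 1,x\rangle$. Moreover,
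\[ \dim B/J=3+\dim B/F_1^2\ge4.\]
\end{lemma}
\begin{proof}
Set $V=F_1^2$. Since $F_1$ generates $B$, we have $F_1^3\neq V$. The $c_\lambda$ thus form a nonzero vector space consisting of cubes, which must be one dimensional. Let $S\subset F_1$ be the kernel of the corresponding linear form, and choose $x\in F_1\setminus S$. Then $1\in S$, $SV\subset V$, and $F_1^3=V\oplus\C x^3$. Set $Y=\{y\in S: yx^3\in V\}$, so that $F_1=\langle1,x\rangle\oplus Y$. The subspace $V+\sum_{j\ge3}\C x^j$ is stable under $x$ and $S$, hence equals $B$.

For $v\in V$, write $xv=Xv+\varphi(v)x^3$, with $X$ an endomorphism of $V$ and $\varphi\in V^\vee$. Let $y\in Y$. Comparing $y(xv)\in V$ with $x(yv)$, we find $\varphi(yv)=0$ and
\[ (Xy-yX)v=\varphi(v)\,yx^3.\]
It follows that, for all $j\ge0$,
\[ \varphi\big(X^j(yx^3)\big)=\tr\big(X^j(Xy-yX)\big)=0.\]
By induction on $j$, we get $x^j\cdot yx^3=X^j(yx^3)\in V$. Hence $J=YB$ lies in $V$. The image of $V$ in $B/J$ is the proper subspace $\langle1,x,x^2\rangle$, which gives the last formula.
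\end{proof}

\section{Three Deformations}\label{sec:def}

\subsection{Moving a divisor}
For $0\le\gamma\le m$, denote by $L(m,\gamma)$ the singularity
\[ \C\oplus tF\oplus t^2R^m\subset R^m,\]
where $F\subset\C^m$ is a general subspace of codimension $\gamma$. Its $\delta$ invariant is $m+\gamma-1$. The following is known \cite{Pin,Ste89}; we recall the argument.

\begin{lemma}\label{lem:L}
$L(m,\gamma)$ is smoothable if $m\le9$, or $\gamma\le2$, or $\gamma=3$ and $m\le14$.
\end{lemma}
\begin{proof}
In these cases, there are a smooth curve $X$ of genus $\gamma$ and a reduced non-special divisor $D$ of degree $m$ with $H^0(K_X)|_D=F^\perp$ in a suitable trivialization. This is clear for $\gamma\le2$. For $\gamma\ge3$ it says that a canonical curve passes through $m$ general points of $\P^{\gamma-1}$. Plane quartics pass through $14$ general points, and canonical curves of genus $\gamma\ge4$ pass through at least $\gamma+5$ \cite{Ste89,LV}. The ring $\bigoplus_jH^0(X,jD)$ now gives a flat degeneration of $X\setminus D$ to the spectrum of
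\[ \bigoplus_j H^0(X,jD)/H^0(X,(j-1)D)=\C\oplus F\oplus\C^m\oplus\C^m\oplus\cdots.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:scott}
Let $X$ be a reduced affine curve and $E\subset X$ an effective Cartier divisor of degree $m>0$. Let $M$ be a subspace with $H^0(O_X(-2E))\subset M\subset H^0(O_X(-E))$, of codimension $\gamma$ in the latter. Then $\spec(\C\oplus M)$ deforms to a curve whose singularities are those of $X$ together with one $L(m,\gamma)$.
\end{lemma}
\begin{proof}
Move $E$ to a reduced divisor in the smooth locus, by adding a constant to its local equations. Any subspace of $O_X(-E)/O_X(-2E)$ defines a subring as in the statement. We thus have a flat family of curves over a Grassmann bundle, and its general member is as claimed.
\end{proof}

In particular, a transversal order of height at most $2$ deforms to the singularities of $A'$ together with $L(d,h_2)$.

\subsection{Adding the square of an adjoint}
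\begin{proposition}\label{prop:adjoint}
Let $A$ be a local order of rank $d\ge2$ with $\n^{j}\neq0$, where $2(j+1)>d$. Then $A$ deforms to covers whose fiber over $t=0$ is the disjoint union of a reduced point and a scheme $Q$ of length $d-1$, and whose singularities outside $Q$ are plane curve singularities. If the fiber of $A$ is not planar, then $Q$ is local and not curvilinear.
\end{proposition}
\begin{proof}
Take $j$ maximal and choose $x\in\m$ with $x^j\notin tA$. After changing $x$ modulo $t$, we may assume that $R[x]=R[X]/(\chi)$ with $\chi$ monic of degree $d$. Set $w=d-j-1$, so that $2w<d$.

The elements $1,x,\dots,x^j$ are part of a basis of $A$. Choose $\eta\in\Hom_R(A,R)$ with $\eta(x^i)=0$ for $i<j$ and $\eta(x^j)=1$. The $R[x]$-module $\Hom_R(R[x],R)$ is freely generated by the functional $\theta$ that extracts the coefficient of $x^{d-1}$. Thus $\eta=q(x)\theta$, where the polynomial $q$ is given by
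\[ q/\chi=\sum_{i\ge0}\eta(x^i)X^{-i-1}.\]
We see that $q$ is monic of degree $w$, that $q\equiv X^w \pmod t$, and that $q(x)A\subset R[x]$. If $w>0$, we add a suitable high power of $t$ to $q$ to make it coprime to $\chi$. This preserves all three properties.

Let $I\subset R[X]$ be the preimage of $q(x)A$. Then $I^2\subset qI+(\chi)$. Set
\[ \chi_\tau=\chi+\tau X^{d-1-2w}q^2.\]
For $u,u'\in I$, an expression $uu'=qv+z\chi$ with $v\in I$ can be rewritten as
\begin{equation}\label{eq:product}
 uu'=q\,(v-\tau zX^{d-1-2w}q)+z\chi_\tau.
\end{equation}
Hence $A_\tau=I/(\chi_\tau)$ is an algebra with product $uu'/q$ and unit $q$. As $\chi_\tau$ is monic, the $A_\tau$ form a flat family, and $A_0=A$. Away from $\mathfrak p=(t,X)$, the curve $\spec A_\tau$ is the plane curve $\chi_\tau=0$. Since $\chi_\tau\equiv X^{d-1}(X+\tau)\pmod t$, the first assertion follows.

Suppose the fiber of $A$ is not planar. Then $w>0$, and $A/\mathfrak pA$ is a local algebra that is not curvilinear. It suffices to show that $A_\tau/\mathfrak pA_\tau\cong A/\mathfrak pA$. Since $q^2\in\mathfrak pI$, both have the underlying space $I/(\mathfrak pI+(\chi))$. By \eqref{eq:product}, the products agree if $z$ always lies in $\mathfrak p$. If some $z$ does not, then in $R[X]_{\mathfrak p}/(q)$ the square of the image of $I$ is generated by the non-zero divisor $\chi$. The image of $I$ is then invertible, hence principal. So $I_{\mathfrak p}$ has two generators and $\dim A/\mathfrak pA\le2$, a contradiction.
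\end{proof}

\subsection{Attaching a line}
Let $A$ be collinear of height $3$. With the notation of Lemma~\ref{lem:line}, set $Z=\spec B/J$ and let $\ell\geq4$ be its length. The scheme $Z$ lies in $C'=\spec A'$, and $x$ embeds it in $\A^1\subset\P^1$. Let
\[ \widehat C=C'\cup_Z\P^1\]
be the reduced curve obtained by gluing along $Z$.

\begin{proposition}\label{prop:attach}
If the singularities of $\widehat C$ and the singularity $L(d-1,\rho+3-d-\ell)$ are smoothable, then so is $A$.
\end{proposition}
\begin{proof}
Let $X$ be an irreducible projective curve whose only singularity is $A$. Let $X'$ be its blowup, $E=\spec B$ the exceptional divisor, and $\widehat X=X'\cup_Z\P^1$. Glue $O_{X'}(-E)$, trivialized by $t$, to $O_{\P^1}(1)$, trivialized over $\A^1$. This gives a line bundle $\mathcal M$ on $\widehat X$. Choose a reduced divisor $G\subset X'\setminus E$ of large degree. Restriction to $\P^1$ shows that
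\begin{equation}\label{eq:vanish}
 H^1(\widehat X,\mathcal M^j(iG))=0\qquad\text{for }-1\le j\le2\text{ and }i\ge1.
\end{equation}
For $j=1,2$, restriction to $X'$ identifies $H^0(\widehat X\setminus G,\mathcal M^j)$ with the space $M_j$ of functions on $X'\setminus G$ that near $E$ have the form $t^jf$, with $f|_Z\in\langle1,\dots,x^j\rangle$. Let $M$ be the ideal of the singular point in the affine curve $X\setminus G$. Lemma~\ref{lem:line} and the inclusions $F_1^2\subset F_2$ and $t^3A'\subset A$ give
\[ M_2\subset M\subset M_1,\qquad \dim M_1/M=(\rho+1-d)-(\ell-2).\]

There are no local-to-global obstructions for reduced curves, so $\widehat X$ has a smoothing $\mathcal X$ over $S=\C[[\tau]]$. The line bundle $\mathcal M^{-1}(G)$ extends to $\mathcal X$. It has a section that cuts out $E+G$ on $X'$ and is zero on $\P^1$. By \eqref{eq:vanish}, the section extends as well. Its divisor is a disjoint union $\mathcal E\sqcup\mathcal G$, where $\mathcal G$ restricts to $G$ and $O(-\mathcal E)$ restricts to $\mathcal M$. On the generic fiber, $\mathcal E$ has degree $d-1$.

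Set $N_j=H^0(\mathcal X\setminus\mathcal G,O(-j\mathcal E))$. By \eqref{eq:vanish}, we have $N_j/\tau N_j=M_j$ for $j=1,2$. The $S$-module $N_1/N_2$ is finite because $\mathcal E$ is proper, and free because $M_2\to M_1$ is injective. Lift $M/M_2$ to a direct summand, and let $N\subset N_1$ be its preimage. As $N^2\subset N_2$, the sum $S\oplus N$ is a subring of $N_0$. A multiple of $\mathcal G$ is base point free, so $N_0$ is of finite type over $S$. So is $S\oplus N$, since the quotient of the two is finite over $S$.

Thus $\spec(S\oplus N)$ is a flat deformation of $X\setminus G$. Its geometric generic fiber is as in Lemma~\ref{lem:scott}, built from a smooth curve with $m=d-1$ and $\gamma=\rho+3-d-\ell$. That lemma holds over any algebraically closed field of characteristic zero, and the result follows.
\end{proof}

\section{Counting Orders}\label{sec:count}
The goal of this section is to bound defects from below.

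\subsection{Orders of height at most three}
Let $\F$ be a family of transversal orders of rank $d$ and defect $a$. Denote by $a'$ the defect of the family of their blowups. Since blowing up lowers $b$ by $2\rho$, we have
\begin{equation}\label{eq:fiber}
 a\ge a'+2\rho-\dim\{A\subset A' : A\in\F\text{ has blowup }A'\}
\end{equation}
for a general blowup $A'$. If $s\le2$, then $A$ is determined by $A'$ and $F_1$. Hence
\begin{equation}\label{eq:two}
 a\ge a'+2h_1+4h_2-h_1h_2=a'+8-(h_1-4)(h_2-2).
\end{equation}
Thus $a-a'$ is at least $4$ for $d=3$, at least $6$ for $d=4$, and at least $7$ for $5\le d\le9$.

Now suppose $s=3$ and $d\in\{8,9\}$. Set
\[ \nu=h_1+\dim F_2/F_1^2,\qquad \kappa=(h_3-1)(\nu-3).\]
We have
\begin{equation}\label{eq:kappa}
 \nu+h_3=d-1-\dim F_1^2/F_1.
\end{equation}
So $\kappa\le2$, and $\kappa\le1$ if $\dim F_1^2/F_1\ge2$.

Let $\lambda\in(F_1^2)^\perp$ be general, of rank $\ell$ and with kernel ideal $K$. Let $p+1$ be the dimension of the image of $F_1$ in $B/K$. This image generates $B/K$ and is isotropic, so $p\ge1$ and $\ell\ge2p+2$. Define the \emph{excess}
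\[ e=\dim\{\mu\in B^\vee:\mu\text{ has rank }\ell\}-\ell.\]
Note that $e\le d-\ell\le5$. If $B$ is curvilinear, it has finitely many ideals and $e=0$. Finally, set
\[ N=4d-h_1(d+1-h_1)-\ell+(h_1-p)(\ell-2-p)+\binom{p+1}2.\]

\begin{proposition}\label{prop:count}
With this notation, $a\ge N-\kappa+a'-e$. Furthermore:
\begin{enumerate}
\item $N\ge12$, and $N\ge14$ if $d=9$ and $h_1=6$.
\item If $d=9$ and $p\ge2$, then $N\ge13$ unless $(h_1,p,\ell)=(3,3,9)$.
\item If $(h_1,p,\ell)=(3,3,9)$, $B$ is reduced and $\dim F_1^2/F_1\le2$, then the inequality for $a$ is strict.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $A'$. The order $A$ is determined by the flag $F_1\subset F_2$ and a point of an affine space under $\Hom(F_1/\C,B/F_2)$. Given $F_1$, the space $F_2\supset F_1^2$ depends on $h_3(\nu-h_1)$ parameters. If the $F_1$ that occur depend on $f$ parameters, then \eqref{eq:fiber} gives
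\begin{equation}\label{eq:f}
 a\ge a'+2\rho-f-h_3\nu.
\end{equation}

The pairs $(F_1,[\lambda])$, with $\lambda$ general in $(F_1^2)^\perp$, depend on $f+h_3+\nu-h_1-1$ parameters. We count them again, choosing $\lambda$ first. Each component of the locus of functionals of rank $\ell$ is stable under $B^\times$, so it is not contained in the hyperplane $\lambda(1)=0$. This leaves at most $\ell+e-2$ parameters for $[\lambda]$. The image of $F_1$ in $B/K$ corresponds to an isotropic $p$-dimensional subspace of the non-degenerate space $1^\perp/\C$, of dimension $\ell-2$. Lastly, $F_1$ is determined by the subspace $F_1\cap K\subset K$, of dimension $h_1-p$, and by the lifts of $p$ vectors. Therefore
\begin{equation}\label{eq:pairs}
 f+h_3+\nu-h_1-1\le(\ell+e-2)+p(\ell-2-p)-\binom{p+1}2+h_1(d-\ell-h_1+p).
\end{equation}
Substituting this and $2\rho=4(d-1)-2h_1+2h_3$ in \eqref{eq:f} yields the inequality for $a$.

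If $h_1=p$, then $h_1\le3$ and $N\ge3d-h_1(d+1-h_1)+\binom{h_1+1}2$, with equality only if $\ell=d$. For $h_1=1,2,3$, the right side is $17,13,12$ when $d=8$, and $19,14,12$ when $d=9$. If $h_1>p$, then $N$ is non-decreasing in $\ell$. Putting $\ell=2p+2$ gives
\[ N\ge 4d-4-h_1(d-h_1)+(p-1)\left(h_1-2-\tfrac p2\right).\]
The last term is non-negative, and for $p\ge2$ it is positive unless $h_1=3$. This proves (1) and (2).

For (3), the variety of all pairs with $(h_1,p,\ell)=(3,3,9)$ in $B=\C^9$ is irreducible, and its dimension is the right side of \eqref{eq:pairs}. It contains a pair with $F_1=\langle1,x,x^2,x^3\rangle$, where $x$ generates $B$ and $\lambda$ extracts the coefficient of $x^8$. So its general point has $\dim F_1^2/F_1\ge3$, and \eqref{eq:pairs} is strict.
\end{proof}

\subsection{The contribution of the blowup}\label{sec:blowup}
To use Proposition~\ref{prop:count}, we must compare $a'$ with $e$. We do so under an inductive hypothesis. Fix $\delta_0$ such that all singularities of multiplicity at most $9$ with $\delta<\delta_0$ are smoothable. Call an order or a cover \emph{small} if its rank is at most $9$ and its total $\delta$ invariant is less than $\delta_0$. The small covers form an open substack of $\U_{d,b}$ of pure dimension $b$.

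\begin{lemma}\label{lem:compare}
Let $\mathcal P$ be a constructible class of small local orders, all of whose families have defect at least $\alpha$. Then the locus of small covers having a germ in $\mathcal P$ over $t=0$ has codimension at least $\alpha$. A family of small orders that lie outside this locus but deform into it has defect at least $\alpha+1$.
\end{lemma}
\begin{proof}
If the germ accounts for $b_1$ branch points, it depends on at most $b_1-\alpha$ parameters. The rest of the cover is smoothable, so it depends on at most $b-b_1$. The second statement holds because the boundary of a constructible set has smaller dimension than the set.
\end{proof}

\begin{proposition}\label{prop:fibers}
Let $\F$ be a family of small local orders of rank $D$ and defect $a$. If the fibers are curvilinear, then $a\ge D-1$. Otherwise, $a\ge\min(D,7)$.
\end{proposition}
\begin{proof}
We use induction on $D$.

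\emph{Case 1: the fibers are planar.} The stack of algebras of length $D$ is smooth at a planar algebra. An order is an arc in this stack, so the map sending a cover to its fiber over $0$ is smooth along $\F$. The punctual Hilbert scheme of the plane is irreducible of dimension $D-1$, with curvilinear general point \cite{Bri}. Hence the local algebras have codimension $D-1$, and the non-curvilinear local algebras have codimension at least $D$.

\emph{Case 2: the orders are transversal and the fibers are not planar.} By Lemmas~\ref{lem:height} and~\ref{lem:compare}, we may assume $\n^s\neq0$. The blowups are small, so $a'\ge0$. If $s\le2$, we conclude by \eqref{eq:two}.

If $s=3$ and $D\ge8$, Proposition~\ref{prop:count} gives $a\ge10+a'-e$. This suffices if $e=0$. If $e>0$, the blowups are singular. Their translates along the $t$-line then lie in a nowhere dense subset of $\U$, so $a'\ge2$ and $a\ge7$.

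In the remaining cases, $2(s+1)>D$. Proposition~\ref{prop:adjoint}, Lemma~\ref{lem:compare} and induction give $a\ge1+\min(D-1,7)$.

\emph{Case 3: the orders are not transversal and the fibers are not planar.} Let $m<D$ be the multiplicity. Adding a small general element of $\m$ to $t$ turns the germ at the singular point into a transversal order of rank $m$.

Suppose $t\notin\m^2$. The curve has embedding dimension at least $4$, so the new fiber is not planar. Families of such transversal orders have defect at least $6$. For $m\ge6$, this holds by induction. For $m=4,5$, we have $\n^3=0$ for every transversal $t$, so $s\le2$ by Lemma~\ref{lem:height}, and \eqref{eq:two} applies. Lemma~\ref{lem:compare} now gives $a\ge7$.

Suppose $t\in\m^2$. The curve has embedding dimension $r\ge3$, so the new fiber is not curvilinear. Families of such transversal orders have defect at least $4$, by induction if $m\ge4$ and by \eqref{eq:two} if $m=3$. Near a general point of $\F$, choose functions $x_1,\dots,x_r$ that give a basis of $\m/\m^2$ in each member. Replacing $t$ by $t+\sum\tau_ix_i$ defines a map of germs $\F\times\C^r\to\U$. This map is finite, because $t+\sum\tau_ix_i$ lies in $\m^2$ only if all $\tau_i$ vanish. By the first part of Lemma~\ref{lem:compare}, we get $\dim\F+r\le b-4$. Thus $a\ge7$.
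\end{proof}

\begin{corollary}\label{cor:excess}
In Proposition~\ref{prop:count}, suppose that the blowups are small. Then $a'\ge e$, with strict inequality unless $B$ is reduced.
\end{corollary}
\begin{proof}
If $B$ is reduced, then $a'=e=0$. In general, $a'$ is at least the sum of the defects of the local factors of $A'$. A curvilinear factor of $B$ contributes nothing to $e$. Any other factor, of length $D$, contributes at most $D-2$, since its functionals of rank at most one form a line. If all the non-curvilinear factors have $D\le7$, compare the contributions one at a time using Proposition~\ref{prop:fibers}. Otherwise, $a'\ge7>e$.
\end{proof}

\begin{corollary}\label{cor:nine}
A family of small transversal orders of rank $9$ and height at least $3$ has defect at least $8$. If $\n^4=0$, it has defect at least $9$.
\end{corollary}
\begin{proof}
If $s=3$, the defect is at least $10$, by Proposition~\ref{prop:count} and Corollary~\ref{cor:excess}. Suppose $\n^4\neq0$. For planar fibers, the bound $8$ comes from Case 1 above. For the others, it comes from Proposition~\ref{prop:adjoint}, Lemma~\ref{lem:compare} and Proposition~\ref{prop:fibers} with $D=8$. Finally, if $s\ge4$ and $\n^4=0$, the orders deform to transversal orders with $\n^4\neq0$ by Lemma~\ref{lem:height}. Lemma~\ref{lem:compare} then gives the bound $9$.
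\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{theorem}[Main]\label{thm:main}
Every reduced curve singularity of multiplicity at most $9$ is smoothable.
\end{theorem}

Suppose not. Among the non-smoothable transversal orders of rank at most $9$, minimize first $\delta$, then the rank $d$, and then $b$. Call the least value of $\delta$ by the name $\delta_0$, as in \S\ref{sec:blowup}.

Every cover near such an order has a non-smoothable point. By semicontinuity and minimality, this point has the same $\delta$, $d$ and $b$. In particular, it absorbs the whole branch divisor. Replace the order by a general nearby point $A$ of an irreducible component of $\U$. Then $A$ belongs to a family $\F$ of transversal orders such that
\begin{equation}\label{eq:generic}
\parbox{.8\textwidth}{every sufficiently small deformation of $A$ is a translate of a member of $\F$, and has the same numerical invariants as $A$.}
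\end{equation}
Set $a=a(\F)$. We derive a contradiction in four steps.

\subsection{That $A$ has height $3$ and rank $8$ or $9$}
The blowup $A'$ is smoothable by minimality. If $s\le2$, then $A$ is smoothable by Lemmas~\ref{lem:scott} and~\ref{lem:L}. So $s\ge3$.

By Lemma~\ref{lem:height} and \eqref{eq:generic}, we have $\n^s\neq0$. If $2(s+1)>d$, Proposition~\ref{prop:adjoint} deforms $A$ to plane curve singularities and singularities of multiplicity less than $d$. These are smoothable, the latter by minimality. Hence $2(s+1)\le d\le9$, which forces $s=3$ and $d\in\{8,9\}$.

\subsection{That the defect is bounded above}
Write a finite local algebra $Q$ as $\C\{X_1,\dots,X_r\}/(f_1,\dots,f_\mu)$ with $r$ and $\mu$ minimal. Its \emph{deviation} is $\dev Q=\mu-r$.

\begin{lemma}\label{lem:dev}
Let $Q$ have length at most $8$, embedding dimension $r$ and Hilbert function $(H_j)$. Then $\dev Q\le\binom r2+1$, and $\dev Q\le\binom r2$ if $H_2\le2$.
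\end{lemma}
\begin{proof}
By Macaulay's theorem \cite[Theorem~4.2.10]{BH}, the ideal of initial forms has at most $H_j^{\langle j\rangle}-H_{j+1}$ minimal generators of degree $j+1$. So $\dev Q\le\sum_{j\ge1}(H_j^{\langle j\rangle}-H_j)$. The first term is $\binom r2$. The second is $0$ if $H_2\le2$, and $1$ in the remaining cases $H_2=3,4$. The others vanish, since $H_j\le j$ for $j\ge3$.
\end{proof}

For $r\le3$, $r=4$, $r=5$ and $r=6$, the deviation is thus at most $4$, $7$, $10$ and $15$, respectively.

Let $\soc$ be the socle of $A/tA$. An overring $A_1=A+\C v$ of colength one is determined by the line spanned by $tv$ in $\soc$. Only finitely many of these overrings are not local, since such an overring contains a non-trivial idempotent of the normalization. Let $V\subset\P(\soc)$ be the set of local ones, and let $\phi=\dim V$. The set $V$ contains $\P(W_3)$, because $v\in t^2A'$ implies $\m v\subset A$ and $v^2\in \m$. In particular, it is non-empty.

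\begin{proposition}\label{prop:lower}
For $A_1\in V$, set $Q=A/tA_1$. Then $a\le\dev Q+\phi+2$.
\end{proposition}
\begin{proof}
By minimality, $A_1$ is small. Its deformation space thus has pure dimension $b-2$. Let $T$ be the product of this space with the germ of the $t$-line. The universal cover gives an algebra $\mathcal B$ of rank $d$ over $T$. Its special fiber is the local algebra $A_1/tA_1$, which contains $Q$ as a subalgebra of codimension one.

Take a minimal presentation of $Q$ as above. Choose monomials $M_1,\dots,M_{d-1}$, including $1$ and the $X_i$, that form a basis of $Q$. Lift the $X_i$ to sections $x_i$ of $\mathcal B$, and lift $v$, chosen in the maximal ideal of $A_1$, to a section $v$. On the germ $T\times\C^r$, set $\xi_i=x_i+\alpha_iv$. The $M_j(\xi)$ and $v$ form a basis of $\mathcal B$, so we can write
\[ f_l(\xi)=\sum_jz_{lj}M_j(\xi)+y_lv\qquad(1\le l\le\mu),\]
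where the functions $z_{lj}$ and $y_l$ vanish at the origin. Let $G$ be the zero locus of the $y_l$. Then
\[ \dim G\ge b-1-\dev Q.\]
By Weierstrass preparation and Nakayama's lemma, the $M_j$ generate $O_G\{X\}/(f_l-\sum_j z_{lj}M_j)$ as an $O_G$-module. Hence, over $G$, the $M_j(\xi)$ span a subalgebra of $\mathcal B$ of corank one. This subalgebra determines $\alpha$, since it does not contain $v$.

A point of $G$ therefore gives a cover and a codimension one subalgebra of one of its fibers. The preimage of the subalgebra is a cover with two more branch points. We get a map $G\to\U_{d,b}$ sending the origin to $A$. By \eqref{eq:generic}, its image has dimension at most $\dim\F+1=b-a+1$. Up to finite ambiguity, a fiber of this map consists of overrings of colength one of a fixed order, so it has dimension at most $\phi$. Thus $b-1-\dev Q\le b-a+1+\phi$.
\end{proof}

Let $n=\dim\n/\n^2$. The filtration $W$ shows that
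\begin{equation}\label{eq:n}
 n=\nu+\dim W_3/(W_3\cap\n^2),\qquad d-1-n=\dim\n^2\ge\dim F_1^2/F_1+1,
\end{equation}
where the inequality uses $0\neq\n^3\subset W_3$. We choose $A_1\in V$ with $tv\notin\n^2$ if possible. There are two alternatives.
\begin{enumerate}
\item[(I)] The choice is possible. Then $Q$ has embedding dimension $n-1$, and $\phi\le\dim\soc-1$.
\item[(II)] It is not. Then $Q$ has embedding dimension $n$, and $\phi\le\dim(\soc\cap\,\n^2)-1$. Also $W_3\subset\n^2$, so $\nu=n$.
\end{enumerate}

\subsection{That $A$ is collinear}
Suppose not. For a general $\lambda\in(F_1^2)^\perp$, the pairing \eqref{eq:pairing} has rank at least two. Hence $p\ge2$ and $\dim F_1^2/F_1\ge2$, so that $\kappa\le1$ and $n\le d-4\le5$. Proposition~\ref{prop:count} and Corollary~\ref{cor:excess} give $a\ge11$.

Moving $F_2$ among the subspaces of the same dimension that contain $F_1^2$ deforms $A$. By \eqref{eq:generic}, we may thus take $\lambda\in F_2^\perp=W_3^\vee$. The pairing $\lambda(xy)$ on $\n\times\n^2$ then has rank at least two. Since $\n^4=0$, it follows that
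\[ \dim(\soc\cap\,\n^2)\le\dim\n^2-2,\qquad\dim\soc\le\dim\n-4\le4.\]
So $\phi\le3$ always, and $\phi\le5-n$ in alternative (II).

Suppose $n\le4$. Either $Q$ has embedding dimension at most $3$, or it has embedding dimension $4$ and $\phi\le1$. Proposition~\ref{prop:lower} gives $a\le4+3+2$ or $a\le7+1+2$. Both contradict $a\ge11$.

Suppose $n=5$. By \eqref{eq:n}, we have $d=9$ and $\dim F_1^2/F_1=2$, and the fiber has Hilbert function $(1,5,2,1)$. Parts (2) and (3) of Proposition~\ref{prop:count}, with Corollary~\ref{cor:excess}, improve the lower bound to
\[ a\ge13-\kappa\ge12.\]
In alternative (I), the algebra $Q$ has embedding dimension $4$ and $H_2\le2$, so $a\le6+3+2=11$. In alternative (II), we have $\phi=0$ and $a\le10+0+2=12$. But there $\nu=5$, so $h_3=1$ by \eqref{eq:kappa}, and $\kappa=0$. Either way we have a contradiction.

\subsection{That $A$ cannot be collinear}
Consider the curve $\widehat C=C'\cup_Z\P^1$, and let $\ell$ be the length of $Z$. By Proposition~\ref{prop:attach} and Lemma~\ref{lem:L}, it has a non-smoothable point. Since $\ell\le d<d+2\le\rho$, the $\delta$ invariant of this point is at most $\delta(A')+\ell<\delta_0$. Its multiplicity is therefore at least $10$. This forces $d=9$ and makes $A'$ a transversal local order of rank $9$. The fiber $B$ has the quotient $B/J\cong\C[x]/(x^\ell)$, so $A'$ has height at least $3$ by Lemma~\ref{lem:height}.

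\emph{Case 1: $\ell\ge5$.} The local ring of $\widehat C$ is $\widehat A=A'\times_{B/J}\C\{x\}$, of multiplicity $10$. Let $\widehat t$ be a general element of its maximal ideal. The blowup of $\widehat A$ contains $(t,0)/\widehat t$, which is a unit on $C'$ and zero on the line. Hence it contains the idempotent $(0,1)$. But $\widehat t^{\,j}(0,1)$ lies in $\widehat A$ only if $j\ge\ell$. So $\widehat A$ has height at least $5$. By Lemma~\ref{lem:height} and Proposition~\ref{prop:adjoint}, it deforms to plane curve singularities and singularities of multiplicity at most $9$ with $\delta<\delta_0$. It is then smoothable, a contradiction.

\emph{Case 2: $\ell=4$.} Now $F_1^2=F_2$ has codimension one in $B$, and the functional killing it has rank $4$. Thus $h_3=1$, $\kappa=0$ and $n=h_1\le6$.

We claim that $a'-e\ge4$. If the fourth power of the maximal ideal of $B$ is zero, then $a'\ge9$ by Corollary~\ref{cor:nine}, and $e\le5$. If not, then $a'\ge8$, and $e\le4$ because a general functional on $B$ has rank at least $5$. This proves the claim. Proposition~\ref{prop:count} now gives
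\[ a\ge16,\qquad\text{and}\qquad a\ge18\ \text{ if }n=6.\]
On the other hand, $\n^3\neq0$ implies $\dim\soc\le6$ and $\dim(\soc\cap\,\n^2)\le7-n$. So $\phi\le5$ always, and $\phi\le6-n$ in alternative (II). Proposition~\ref{prop:lower} yields
\[ a\le\max(7+5,\,10+1)+2=14\ \text{ if }n\le5,\qquad a\le\max(10+5,\,15+0)+2=17\ \text{ if }n=6.\]
This last contradiction proves Theorem~\ref{thm:main}.\qed

\section{Spaces of Weighted Admissible Covers}\label{sec:hurwitz}

\subsection{Density and irreducibility}
To keep track of the genus and the weight, we need one more local statement. It is close to the results of \cite{Ste96} on singularities of genus at most three.

\begin{proposition}\label{prop:delta}
A non-smoothable reduced curve singularity of multiplicity $m$ satisfies either $m\ge10$ and $\delta\ge m+3$, or $m\ge15$ and $\delta=m+2$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:main}, we have $m\ge10$. Suppose $\delta\le m+2$, that is,
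\[ \delta(A')+\sum_j(j-1)h_j=\delta-m+1\le3.\]
If $s\ge3$, then $s=3$, $h_2=h_3=1$, and $A'$ is smooth. So $A$ is collinear with $\ell=4$. Each singular point of $\widehat C$ consists of two smooth branches, and is a plane curve singularity. As $L(m-1,1)$ is smoothable, Proposition~\ref{prop:attach} gives a contradiction.

Hence $s\le2$, and $A$ deforms to $L(m,h_2)$ and the singularities of $A'$. The latter have $\delta\le3$, hence multiplicity at most $4$, and are smoothable. Lemma~\ref{lem:L} forces $h_2=3$ and $m\ge15$.
\end{proof}

Both cases occur. The singularities $L(10,4)$ and $L(15,3)$ are ten general lines in $\A^6$ and fifteen general lines in $\A^{12}$. Neither is smoothable \cite[Proposition~10]{Ste89}; the second example goes back to \cite{Pin}. Their $\delta$ invariants are $13$ and $17$.

\begin{theorem}\label{thm:hurwitz}
Let $\mathcal X$ be either $\mathscr H^d_{g/h}$, with $c=b$, or $\Hb^d_{g/h}(\epsilon)$, with $\epsilon b+2h-2>0$ and $c=\min(b,\lfloor1/\epsilon\rfloor)$.
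\begin{enumerate}
\item $\mathcal H^d_{g/h}$ fails to be dense in $\mathcal X$ if and only if $d\ge10$, $g\ge4$, $c\ge26$, or $d\ge15$, $g=3$, $c\ge34$.
\item If $b>0$, then $\mathcal X$ is irreducible if and only if $\mathcal H^d_{g/h}$ is dense and either $h=0$ or $d$ is prime.
\end{enumerate}
\end{theorem}
\begin{proof}
By \cite[\S5]{Deo}, a point of $\mathcal X$ lies in the closure of $\mathcal H^d_{g/h}$ if and only if the singularities over its branch points are smoothable. A singularity over a branch point, of multiplicity $m$ and with $r$ branches, satisfies
\[ m\le d,\qquad 2\delta\le c,\qquad \delta-m+1\le\delta-r+1\le g.\]
The last inequality holds because normalizing the point produces at most $r$ connected components. Proposition~\ref{prop:delta} now shows that the conditions in (1) are necessary.

Conversely, let $(m,\gamma)$ be $(10,4)$ or $(15,3)$, according to the case, and set $\delta=m+\gamma-1$. Take a smooth curve $P$ of genus $h$ and an \'etale cover of degree $d$, connected if $h>0$. Glue $m$ points of one fiber into $L(m,\gamma)$. In $b/2-\delta$ other fibers, glue a pair of points into a node. If $h=0$, the number of nodes is $(d-m)+(g-\gamma)$, which is enough to make the curve connected. The branch divisor has one point of multiplicity $2\delta\le c$ and otherwise only double points. We have constructed a point of $\mathcal X$ that is not smoothable.

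For (2), it remains to decide when the smooth stack $\mathcal H^d_{g/h}$ is connected. For $h=0$, it always is, by the theorem of Clebsch and Hurwitz. Let $h>0$. The covers that are surjective on fundamental groups form a single connected component, by Gabai and Kazez \cite{GK}. This component is non-empty: the commutator of $(1\,2\,\cdots\,d)$ and $(1\,2)$ is a product of two transpositions, and $b\geq 2$ is even. Every other cover factors through a non-trivial \'etale cover of degree less than $d$. Simply branched covers of the latter kind exist precisely when $d$ is composite.
\end{proof}

\subsection{Examples}
\begin{example}[Moduli of reduced curves]
A reduced projective curve is smoothable if its singularities are. By Theorem~\ref{thm:main}, the stack of connected reduced projective curves of genus $g$ with singularities of multiplicity at most $9$ is irreducible for every $g$. With $10$ in place of $9$, it is reducible for every $g\ge4$.
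\end{example}

\begin{example}[Monomial curves]
Every monomial curve of multiplicity at most $9$ is smoothable. By Pinkham \cite{Pin}, a smoothing of negative weight exists only for a Weierstrass semigroup, and there are non-Weierstrass semigroups of multiplicity $8$ \cite{Kom}. Thus, even for a graded singularity, the smoothing in Theorem~\ref{thm:main} cannot always be taken to have negative weight.
\end{example}

Theorem~\ref{thm:hurwitz} says when extra components appear, but does not list them.

\begin{question}
Does every non-smoothable singularity of multiplicity $10$ deform to a curve whose singularities are all of the form $L(10,4)$?
\end{question}

\end{document}
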